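\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\msh}{\mu\mathsf{sh}}
\newcommand{\mhom}{\mu\mathsf{hom}}
\newcommand{\sss}{\mathsf{ss}}
\newcommand{\Jac}{\overline{\mathsf{Jac}}}
\newcommand{\Loc}{\mathsf{Loc}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\QCoh}{\mathsf{QCoh}}
\newcommand{\Sym}{\mathsf{Sym}}
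\newcommand{\Fl}{\mathsf{Fl}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\sym}{\mathfrak S}
\newcommand{\re}{\operatorname{Re}}

\title{Homological mirror symmetry for compactified Jacobians of planar curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be an integral projective curve of arithmetic genus $g$ on a holomorphic symplectic surface, with arbitrary singularities. Its compactified Jacobian is a fibre of a Lagrangian fibration, such as the Hitchin or the Beauville--Mukai system. We prove that microsheaves supported on this fibre are equivalent to quasi-coherent complexes on a smooth affine variety of dimension $2g$, which parametrises rank one microsheaves on the curve. The proof passes through the Hilbert scheme of points of the surface, where we establish a microlocal McKay correspondence. In particular, the Jacobi factor of any plane branch is mirror to a variety of flags attached to a positive braid.
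\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mirror symmetry for a Lagrangian fibration starts from two Fourier transforms on a smooth fibre. Suppose that the fibre is the Jacobian of a smooth curve $C$ of genus $g$. Mukai's transform identifies its coherent sheaves with those on the dual abelian variety. The Mellin transform identifies its local systems, which are the A-branes supported on it, with quasi-coherent sheaves on the torus $(\CC^*)^{2g}$ of rank one local systems on $C$.

When $C$ is integral with planar singularities, the fibre is the compactified Jacobian $\Jac_C$. Arinkin \cite{Ari} extended the first transform to this setting. For nodal curves, Franco, Hanson, Horn and Oliveira \cite{FHHO} computed it on the strata coming from partial normalisations, with the aim of understanding mirror symmetry over the discriminant of the Hitchin system.

This article extends the second transform to the same class of curves as Arinkin's. Local systems no longer suffice: a cuspidal cubic is its own compactified Jacobian and is simply connected. The A-branes supported on a singular Lagrangian $\Lambda$ are instead modelled by the category $\msh(\Lambda)$ of \emph{microsheaves} \cite{KS,NS}. We compute this category for $\Lambda=\Jac_C$.

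\subsection{Outline of results}
Let $S$ be a holomorphic symplectic surface, not necessarily compact, and let $C\subset S$ be an integral projective curve of arithmetic genus $g$. Then $\Jac_C$ is a Lagrangian fibre in the moduli space of one-dimensional sheaves on $S$. Cotangent bundles of curves give all $\GL_r$-Hitchin fibres over the elliptic locus, and K3 surfaces give the Beauville--Mukai fibres over integral curves. Every integral projective curve with planar singularities occurs for some $S$ (Remark \ref{re all curves}).

Fix a smooth point $\infty\in C$. Let $\Loc_C$ be the affine scheme of rank one microsheaves on $C\setminus\infty$, defined in \eqref{eq Loc}. For smooth $C$ it is $(\CC^*)^{2g}$.

\begin{thmA}[Theorem \ref{tm main} and Proposition \ref{pr flags}]
The scheme $\Loc_C$ is a smooth irreducible affine variety of dimension $2g$, and there is an equivalence
\[
\msh(\Jac_C)\simeq\QCoh(\Loc_C).
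\]
It takes the microstalk at a smooth point of $\Jac_C$ to the functor of global sections, and the compact objects to $D^b\mathsf{Coh}(\Loc_C)$.
\end{thmA}

The proof follows Deligne's approach to geometric class field theory, in which symmetric powers descend along the Abel--Jacobi map (see \cite{Lau}). For a singular curve this map is defined on the Hilbert scheme $C^{[n]}$, while symmetric powers of microsheaves live on $C^n$. Arinkin bridges the corresponding gap with Haiman's isospectral Hilbert scheme. We bridge it with a McKay correspondence for microsheaves (Theorem \ref{tm McKay}), inspired by the localisation theorem of Kashiwara and Rouquier \cite{KR}. The main step is to show that Springer induction has a right adjoint which is local on the symmetric product. The unit and counit can then be tested at generic points, where the singularities of $C$ play no role.

\subsubsection*{Class field theory}
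Theorem A shows that a singular fibre carries branes with the same morphisms as a smooth torus does. The following is its restriction to complexes of finite length.

\begin{corB}
There is a bijection $\mathcal E\mapsto F_{\mathcal E}$ between isomorphism classes of rank one microsheaves on $C\setminus\infty$ and on $\Jac_C$. Every microsheaf on $\Jac_C$ with finite-dimensional microstalk is an iterated extension of shifts of the $F_{\mathcal E}$, and
\[
\Ext^*(F_{\mathcal E},F_{\mathcal E'})\cong
\begin{cases}H^*((S^1)^{2g},\CC)&\text{if }\mathcal E\cong\mathcal E',\\ 0&\text{otherwise.}\end{cases}
\]
\end{corB}

\subsubsection*{Jacobi factors}
If $C$ is rational with a single unibranch singularity, then $\Jac_C$ is the \emph{Jacobi factor} of that singularity. Topologically, it is a component of an elliptic affine Springer fibre in the affine Grassmannian of $\GL_e$. Write the branch as $y=\varphi'(x)$, where $\varphi$ is a Puiseux series with $e$ conjugates and $\varphi(0)=0$. Over a small circle the conjugates trace a positive braid $b$. Let $\Fl(b)$ be the variety of cyclic sequences of complete flags in $\CC^e$ whose relative positions spell out $b$.

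\begin{corC}[Proposition \ref{pr flags}]
For the Jacobi factor of any plane branch, $\msh(\Jac_C)\simeq\QCoh(\Fl(b)/\PGL_e)$.
\end{corC}

\subsection{Hitchin fibres and Langlands duality}
Shende \cite{She} constructed microsheaves from smooth Hitchin fibres as candidate Hecke eigensheaves. Bezrukavnikov and Kapranov \cite{BK} described microsheaves on nodal curves. Gammage, McBreen and Webster \cite{GMW} proved mirror symmetry for the hypertoric Lagrangians which model compactified Jacobians of nodal curves.

Beyond nodes, the closest earlier work is that of Bezrukavnikov, Boixeda Alvarez, McBreen and Yun. They proposed a Langlands correspondence between microsheaves on \emph{homogeneous} affine Springer fibres and coherent sheaves on spaces of Stokes data \cite{BBMY1}, and proved an equivalence of this kind for the fibre related to the small quantum group \cite{BBMY2}. Corollary C is a counterpart in the affine Grassmannian of $\GL_e$, with no homogeneity assumption. Mirror symmetry is also known for affine Toda systems \cite{JY}, for Painlev\'e character varieties \cite{BHOS}, and for a class of cluster varieties containing braid varieties \cite{HS}. We do not use these results.

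Compact microsheaves on the skeleton of a Weinstein manifold compute its wrapped Fukaya category \cite{GPS}, which is why we call Theorem A mirror symmetry. We work with microsheaves throughout and prove no comparison with Floer theory. Reducible and non-reduced curves are not treated.

\subsection{Structure of the paper}
Section \ref{se prelim} recalls microsheaves and proves a representability lemma. Section \ref{se curves} studies microsheaves on plane curves and their products. Section \ref{se McKay} proves the McKay correspondence. In Section \ref{se main} we descend to $\Jac_C$, prove Theorem A and describe the mirror by flags.

\section{Microsheaves on complex Lagrangians}\label{se prelim}

\subsection{Conventions and recollections}
Sheaves are unbounded complexes of $\CC$-vector spaces, categories are $\CC$-linear stable $\infty$-categories, and functors are derived. \emph{Constructible} means weakly $\RR$-constructible, with no finiteness condition on stalks.

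Let $N$ be a real analytic manifold. We view $J^1N=T^*N\times\RR$ as an open subset of the cosphere bundle of $N\times\RR$, where $(x,\xi,t)$ stands for the ray of $dt-\xi$. For a sheaf $F$ on $N\times\RR$, let $\sss(F)\subset J^1N$ be the part of its microsupport lying there. We say that $F$ \emph{vanishes at} $p$ if $p\notin\sss(F)$, and that a morphism is \emph{invertible at} $p$ if its cone vanishes at $p$. To an open set $\Omega\subset J^1N$ attach the quotient of the category of sheaves by those vanishing on $\Omega$. The sheafification of this presheaf is $\msh$, and its Hom sheaves are $\mhom$.

Holomorphic covectors are identified with their real parts. For a holomorphic function $\varphi$ put $E_\varphi=\CC_{\{t\geq\re\varphi\}}$, so that $\sss(E_\varphi)$ is the $1$-jet of $\re\varphi$.

Nadler and Shende \cite{NS} define $\msh$ on any contact manifold with a Maslov datum, and a holomorphic symplectic manifold $W$ has a canonical datum \cite[Theorem 1.1]{CKNS}. A locally closed complex isotropic subvariety $\Lambda\subset W$ lifts locally to $\hat\Lambda\subset W\times\RR$, the graph of a continuous primitive of the real part of a Liouville form. The lift is subanalytic and unique up to translation. The objects supported on it therefore form a sheaf of categories $\msh_\Lambda$ on $\Lambda$, with global sections $\msh(\Lambda)$. This sheaf can be twisted by classes in $H^2(\Lambda,\mathbb Z/2)$. We use the following standard facts.

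\begin{itemize}
\item[(M1)] The sheaf $\msh_\Lambda$ is constructible, with compactly generated values, and its restriction functors preserve limits and colimits. Its germs are represented by constructible sheaves. At a smooth Lagrangian point its stalk is the category $\Vect$ of complexes, and restriction to this stalk is the \emph{microstalk}. The support of an object is a union of Lagrangian components of $\Lambda$. Sections over a compact subanalytic set form a category of finite type in the sense of \cite{TV}, being a finite colimit of quotients of module categories of finite posets by finitely many compact objects. See \cite[Theorem 6.5.4]{KS}, \cite[\S3]{Nad}, \cite[\S4]{GPS} and \cite[\S2]{KL}.

\item[(M2)] Suppose that $\hat\Lambda\subset J^1N$ is finite over $N$, and that its points $p_1,\dots,p_r$ over $x$ all have $t=0$. Then $\prod_i\msh_{\Lambda,p_i}$ is the category of germs along $\{x\}\times\RR$ of sheaves which are zero for $t\ll0$ and whose non-zero microsupport lies in $\hat\Lambda$. This is the microlocal cut-off lemma; see \cite[\S\S5.2, 6.1]{KS} and \cite[\S3]{Nad}.

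\item[(M3)] For a finite set $P\subset J^1N$, the quotient by the sheaves vanishing at $P$ is $\prod_{p\in P}\msh_p$. If $F$ is constructible, morphisms from $F$ to $G$ in this quotient are given by $\varinjlim\Hom(F',G)$, over the maps $F'\to F$ which are invertible at $P$ and have $F'$ constructible \cite[Proposition 4.4.4, Theorem 6.1.2]{KS}.

\item[(M4)] Let $Q\subset W$ be a complex coisotropic submanifold and $q:Q\to W'$ a holomorphic submersion with $q^*\omega_{W'}=\omega_W|_Q$. For $\Lambda\subset W'$, the sheaf $\msh_{q^{-1}\Lambda}$ is locally isomorphic to $q^{-1}\msh_\Lambda$. Its pullback along a $C^\infty$ section of $q$ is $\msh_\Lambda$ twisted by $c_1(T_q)$, where $T_q$ is the relative tangent bundle. For a complex manifold $N$, the canonical sheaf on $T^*N$ differs from the one defined on $J^1N$ by the twist $c_1(TN)$. Indeed, $\msh$ is constructed by such thickenings \cite{NS}, and the Maslov datum of a complex polarisation differs from the canonical one by its first Chern class \cite[\S3]{CKNS}.
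\end{itemize}

\subsection{Representing microsheaves by sheaves}
Integral transforms act on sheaves, so we need to undo the sheafification in the definition of $\msh$. The next lemma is a variant of the doubling construction of Guillermou \cite{Gui} and Nadler--Shende \cite{NS}.

Let $\bar Z\subset T^*N$ be a compact subanalytic set on which the Liouville form vanishes, and put $Z=\bar Z\times\{0\}$. Call a sheaf $F$ \emph{tame} if $\sss(F)$ lies in a countable union of smooth Legendrian submanifolds. Constructible sheaves are tame. For compact $Z'\subset Z$, let $\mathcal P(Z')$ be the quotient of the category of tame sheaves by those vanishing along $Z'$.

Let $h:T^*N\to[0,1]$ be smooth with compact support. It generates a contact flow on $J^1N$, equal to $t\mapsto t+sh$ where $h$ is locally constant. This flow acts on sheaves, $F\mapsto F^s$, compatibly with microsupports, and for $s>0$ there is a natural map $F^{-s}\to F$ \cite{GKS,Kuo}. Denote its cone by $\mathsf c_hF$. The support and the non-zero microsupport of $\mathsf c_hF$ lie over $\operatorname{supp}(h)$, and $\mathsf c_h$ preserves tameness.

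If $F$ is tame, Sard's theorem shows that $\sss(F)$ misses $\bar Z\times\{s\}$ for almost all $s$. We always take $s$ small and with this property. Then:
\begin{itemize}
\item[$(*)$] Suppose that near each point of $\sss(F)\cap Z'$ the function $h$ is identically $0$ or identically $1$. Then $F\to\mathsf c_hF$ is invertible at the points of $Z'$ near which $h=1$, and $\mathsf c_hF$ vanishes at the other points of $Z'$.
\end{itemize}

\begin{lemma}\label{lm represent}
If $F$ is constructible and $G$ is tame, then $\Hom_{\mathcal P(Z)}(F,G)=\Gamma(Z,\mhom(F,G))$. Moreover, every microsheaf defined near $Z$ with subanalytic Legendrian support is represented near $Z$ by a tame sheaf.
\end{lemma}

\begin{proof}
We claim that for compact $Z_1,Z_2\subset Z$,
\[
\mathcal P(Z_1\cup Z_2)=\mathcal P(Z_1)\times_{\mathcal P(Z_1\cap Z_2)}\mathcal P(Z_2).
\]
Let $\mathcal N_i\subset\mathcal P(Z_1\cup Z_2)$ consist of the objects vanishing along $Z_i$. All four functors in the square are Verdier quotients. The claim therefore follows formally if $\mathcal N_1$ and $\mathcal N_2$ are mutually orthogonal and every object vanishing along $Z_1\cap Z_2$ lies in $\mathcal N_1\oplus\mathcal N_2$.

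Suppose that $K$ vanishes along $Z_1\cap Z_2$. The compact sets $\sss(K)\cap Z_i$ are disjoint. Take $h_i$ equal to $1$ near the $i$-th set and to $0$ near the other. By $(*)$, the map $K\to\mathsf c_{h_1}K\oplus\mathsf c_{h_2}K$ is the required splitting.

A morphism from $\mathcal N_1$ to $\mathcal N_2$ is represented, after replacing its target by an isomorphic object, by a map of sheaves $K_1\to K_2$. Take $h$ equal to $1$ near $\sss(K_2)\cap Z_1$ and to $0$ near $\sss(K_1)\cap Z_2$. In the quotient we have $K_2\cong\mathsf c_hK_2$, and by naturality the map factors through $\mathsf c_hK_1\cong0$. By symmetry, this proves the claim.

Microsupports are closed, so $\mathcal P(Z')$ is the colimit of the values of $\mathcal P$ on compact neighbourhoods of $Z'$. Hence $\mathcal P(Z')$ is the category of sections over $Z'$ of a sheaf $\mathcal P$ on $Z$ \cite[Theorem 7.3.4.9]{Lur}. By (M3), the map from its Hom sheaf to $\mhom(F,G)|_Z$ is an isomorphism on stalks when $F$ is constructible. This gives the first statement. It also shows that $\mathcal P\to\msh|_Z$ is fully faithful on the subsheaf of objects locally isomorphic to constructible sheaves. A microsheaf as in the second statement lies locally in the image of this subsheaf, and therefore globally.
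\end{proof}

\section{Microsheaves on plane curves}\label{se curves}

In this section and the next, $L\subset\CC^2=T^*\CC$ is a locally closed curve, isomorphic to the complement in $C$ of a closed disc contained in the smooth locus. We assume that the coordinate $x$ is not constant on $L$. The set $L^\circ$ of smooth points at which $x$ is \'etale is connected. On $L^\circ$ the curve is locally a graph $y=\varphi'(x)$, and the sheaves $E_\varphi$ identify microsheaves with local systems. This fixes the degrees of microstalks.

\subsection{Local structure}
Consider a germ $(L,p)$ and translate $x$ so that $x(p)=0$. Over a small disc $D$, the germ consists of $e$ sheets $y=\varphi_i'(x)$, where the $\varphi_i$ are Puiseux series with $\varphi_i(0)=0$. Its \emph{front} is the union of the graphs $t=\re\varphi_i$. Put $D^*=D\setminus0$. By (M2) we regard objects of $\msh_{L,p}$ as sheaves $F$ on $D\times\RR$, and we write $V(F)$ for the stalk at $t\gg0$. The same notation applies to products of curve germs.

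Complex geometry enters through the minimum principle, in the following form.
\begin{itemize}
\item[$(\dagger)$] A positive superharmonic function on $D^*$ cannot tend to $0$ at the origin.
\end{itemize}

\begin{lemma}\label{lm split}
Locally over $D^*$, every $F\in\msh_{L,p}$ is a direct sum $\bigoplus_iM_i\otimes E_{\varphi_i}$ with $M_i\in\Vect$. For any product of curve germs, the functor $V$ is conservative and preserves limits and colimits.
\end{lemma}

\begin{proof}
Fix $x_0\in D^*$. Applying (M2) at each point of the front over $x_0$, we see that near $\{x_0\}\times\RR$ the sheaf $F$ is an iterated extension of sheaves $M_i\otimes E_{\varphi_i}$. On such germs, $\Hom(E_{\varphi_i},E_{\varphi_j})$ is $\CC$ if $i=j$ or $\re\varphi_i(x_0)<\re\varphi_j(x_0)$, and is zero otherwise. So $F$ is a twisted complex $(\bigoplus M_i\otimes E_{\varphi_i},d)$, where the $M_i$ are graded vector spaces and $d_{ij}:M_i\to M_j[1]$ vanishes unless $\re\varphi_i(x_0)<\re\varphi_j(x_0)$. Near $x_0$ put
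\[
\beta(x)=\min\{\re(\varphi_j-\varphi_i)(x):d_{ij}\neq0\}\in(0,\infty].
\]
This is the length of the shortest bounded interval in the barcode of $F|_{\{x\}\times\RR}$, so it is a well-defined function on $D^*$. The set where $\beta=\infty$ is open and closed. If $\beta$ were finite, it would be locally a minimum of harmonic functions and would tend to $0$ at the origin, contrary to $(\dagger)$. Hence $d=0$.

For a product of germs, $V$ is a finite extension of microstalks, so it preserves limits and colimits. Restrict $F$ to a general line through the origin of the base. This restriction is non-characteristic, and the sheets remain distinct on the punctured line. They form a plane curve germ, to which the argument above applies. Thus $V(F)$ is the direct sum of the microstalks of $F$ on all sheets, and $V$ is conservative by (M1).
\end{proof}

\begin{lemma}\label{lm extend}
A sheaf $F$ on $D\times\RR$ belongs to $\msh_{L,p}$ if and only if it splits locally over $D^*$ as in Lemma \ref{lm split}, is zero below the front, is constant above the front, and has $F_{(0,0)}\to V(F)$ invertible.
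\end{lemma}

\begin{proof}
The conditions are necessary by Lemma \ref{lm split} and non-characteristic restriction to $\{0\}\times\RR$. Conversely, they imply that $F$ is constructible, with non-zero microsupport in the union of $\hat L$ and the cotangent space at $(0,0)$. The complement of the ray $dt$ in this space is connected, so it suffices to test the single covector $d\re x$. The microstalk there is the fibre of
\[
F_{(0,0)}\longrightarrow\Gamma(\{\re x<0,\ |x|<\delta\}\times(-\varepsilon,\varepsilon),F),\qquad \delta\ll\varepsilon.
\]
The pushforward of $F$ along $(-\varepsilon,\varepsilon)$ is the constant sheaf $V(F)$, so this fibre is zero.
\end{proof}

Fix $c\in L^\circ$. A microsheaf has \emph{rank one} if its microstalk at $c$ is $\CC$, placed in degree $0$.

\begin{proposition}\label{pr curve}
The microstalk at $c$ identifies $\msh(L)$ with $\Mod(A)$, for a dg algebra $A$ of finite type with $H^i(A)=0$ for $i>0$. If $\mathcal E$ and $\mathcal E'$ have rank one, then $\Ext^*(\mathcal E,\mathcal E')$ lies in degrees $0$ and $1$ and has Euler characteristic $1-2g$.
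\end{proposition}

\begin{proof}
By (M1) the microstalk is conservative and preserves limits and colimits. It is therefore corepresented by a compact generator, whose endomorphisms give $A$. The conditions of Lemma \ref{lm extend} are stable under truncation of sheaves. Hence $\msh_L$ has a t-structure for which microstalks are exact. It follows that the generator lies in degrees $\leq0$, and so does its microstalk $A$.

For $p\in L$, let $\mathcal H$ be the pushforward to $D$ of $\mathcal H om(\mathcal E,\mathcal E')$, so that $\mathcal H_0=\mhom(\mathcal E,\mathcal E')_p$. Restriction to $t\gg0$ maps $\mathcal H$ to the constant sheaf $\mathbb V=\Hom(V(\mathcal E),V(\mathcal E'))$. Let $\mathcal Q$ be the cone. By non-characteristic restriction, $\mathcal H$ and $\mathbb V$ have the same costalk at $0$. Hence, for a small circle $S^1\subset D$, there is a triangle
\[
\mathcal H_0\longrightarrow\mathbb V\longrightarrow\Gamma(S^1,\mathcal Q).
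\]
Locally on $D^*$ we have $\mathcal Q=\bigoplus_{i\neq j}\CC_{\{\re\varphi_i\geq\re\varphi_j\}}$. By duality, $H^1(S^1,\mathcal Q)^*$ consists of the linear maps $u:V(\mathcal E')\to V(\mathcal E)$ which, everywhere on $D^*$, have non-zero entries from sheet $j$ to sheet $i$ only when $\re\varphi_i>\re\varphi_j$. For $u\neq0$, the minimum of $\re(\varphi_i-\varphi_j)$ over these entries is independent of the splittings and contradicts $(\dagger)$. Thus $\mathcal H_0$ lies in degrees $0$ and $1$.

Let $\mu_p$ be the Milnor number. The discriminant of the germ has order $\mu_p+e-1$, so counting arcs gives
\[
\chi(S^1,\mathcal Q)=\sum_{i\neq j}\operatorname{ord}(\varphi_i-\varphi_j)=e(e-1)+\mu_p+e-1.
\]
Therefore $\chi(\mathcal H_0)=1-\mu_p$. Finally, $\mhom(\mathcal E,\mathcal E')$ is a rank one local system on the smooth locus, and $L$ retracts onto a graph whose vertices include its singular points. Its cohomology thus lies in degrees $0$ and $1$, with Euler characteristic $\chi(C)-1-\sum_p\mu_p=1-2g$.
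\end{proof}

Let $R$ be the largest commutative quotient of $H^0(A)$, which is finitely generated, and put
\begin{equation}\label{eq Loc}
\Loc_C=\operatorname{Spec}R.
\end{equation}
This scheme represents families of rank one microsheaves on $L$ with trivialised microstalk at $c$.

\subsection{A K\"unneth formula}
In the models of (M2), the external product of microsheaves is the convolution $F_1*\dots*F_n=a_!(F_1\boxtimes\dots\boxtimes F_n)$, where $a$ adds the $t$-coordinates. It corepresents $G\mapsto\mhom(F_1\boxtimes\dots\boxtimes F_n,a^!G)$ \cite[\S4.4]{KS}, so it is globally defined and symmetric. Kuo and Li \cite{KL} prove a K\"unneth formula for conic Lagrangians. Since $L$ is not conic, we give a direct argument.

\begin{proposition}\label{pr Kunneth}
The external product is an $\sym_n$-equivariant equivalence $\msh(L)^{\otimes n}\simeq\msh(L^n)$.
\end{proposition}

\begin{proof}
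Global sections are limits along functors with left adjoints, and such limits commute with tensor products of categories. So we may work with stalks. By induction, consider the product of a germ $(L,p)$ over $D$ with a product $\Lambda$ of curve germs over a polydisc $U$. By Lemma \ref{lm split}, the functors $V$ on the two factors are corepresented by compact generators $T$ and $T'$. Since $V(T*T')=V(T)\otimes V(T')$, it suffices to show that the tautological element of this space induces $\Hom(T*T',G)\cong V(G)$ for every $G$.

Shrink $D$ so that $T$ and $G$ are defined near $\bar D$. Let $K$ be the pushforward of $\mathcal H om(T,a^!G)$ along $D\times\RR$. This is a sheaf on $U\times\RR$, and
\[
\Hom_{D\times U\times\RR}(T*T',G)=\Hom_{U\times\RR}(T',K).
\]
We estimate its microsupport by \cite[\S5.4, Theorem 6.3.1]{KS}. Interior points of $D$ contribute only $\hat\Lambda$. A point $x\in\partial D$ can also contribute the translate of $\hat\Lambda$ by $-\re\psi(x)$, where $\psi=\varphi_i-\varphi_j$ with $i\ne j$. It does so only if $d\re\psi$ is an outward conormal at $x$, that is, if $x\psi'(x)>0$. As $x\psi'=\operatorname{ord}(\psi)\,\psi\,(1+o(1))$, this forces $\re\psi(x)>0$.

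After shrinking $U$, we thus find $\delta>0$ such that $\hat\Lambda\subset\{|t|<\delta/2\}$ and the non-zero microsupport of $K$ over $t>-\delta$ lies in $\hat\Lambda$. On that region, $K$ is an extension of a constant sheaf and a sheaf $K_0$ as in (M2). Neither $T'$ nor $\CC_{[0,\infty)}$ has morphisms to a constant sheaf. Hence
\[
\varinjlim_U\Hom(T',K)=V(K_0)=\Hom(\CC_{[0,\infty)},K|_{\{0\}\times\RR})=\Hom_{D\times\RR}(T,G|_{D\times\{0\}\times\RR}).
\]
The last equality is non-characteristic base change followed by adjunction. As $D$ shrinks, the right-hand side becomes $V(G)$. The composite is evaluation on the two tautological elements, as required.
\end{proof}

\section{A microlocal McKay correspondence}\label{se McKay}

Let $W=(\CC^2)^{[n]}$ be the Hilbert scheme of the plane and $\mathcal T$ its tautological bundle. On this and other Hilbert schemes, we write $\msh'$ for the twist of $\msh$ by $c_1(\mathcal T)$. This section proves the following result.

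\begin{theorem}\label{tm McKay}
The category $\msh'(L^{[n]})$ is equivalent to the full subcategory of $\Mod(A^{\otimes n}\rtimes\sym_n)$ of modules on whose cohomology $\sym_n$ acts trivially. The microstalk at the divisor $nc$ corresponds to the underlying complex.
\end{theorem}

\subsection{Two thickenings of the Hilbert scheme}
A point of $W$ is a pair of commuting matrices $X,Y$ with a cyclic vector $v$, taken modulo $\GL_n$. Dropping the commutation relation gives a manifold $N$, with
\[
T^*N=\{(X,Y,v;\xi,\eta,w):[X,\xi]+[Y,\eta]+vw=0\}/\GL_n.
\]
The embedding $\sigma:W\to T^*N$ given by $\sigma(X,Y,v)=(X,Y,v;Y,0,0)$ pulls the Liouville form back to $\operatorname{tr}(Y\,dX)$. Near $\sigma(W)$, consider the coisotropic submanifolds
\[
Q_1=\{\eta=0\},\qquad Q_2=\{\xi=Y\}.
\]
Recall that $[X,Y]+vw=0$ with $v$ cyclic forces $w=0$ \cite[Chapter 2]{Nak}. Hence $Q_1$ and $Q_2$ meet transversally in $\sigma(W)$. Both reduce to $W$, through the maps $q_1=(X,\xi,v)$ and $q_2=(X-\eta,Y,v)$.

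For isotropic $\Lambda\subset W$, put $\Lambda_i=q_i^{-1}\Lambda$. Along $\sigma(W)$ we have $c_1(TN)=c_1(\mathcal T)$ and $T_{q_1}=\mathcal End(\mathcal T)$. So (M4) gives
\[
\msh'_\Lambda=\sigma^{-1}\msh_{\Lambda_1},
\]
where from now on microsheaves on $T^*N$ are those defined on $J^1N$.

\begin{lemma}\label{lm perp}
There is an equivalence $G\mapsto G^\perp$ from $\sigma^{-1}\msh_{\Lambda_1}$ to $\sigma^{-1}\msh_{\Lambda_2}$, with natural isomorphisms $\mhom(F,G)\cong\mhom(F,G^\perp)$ along $\sigma(\Lambda)$, for $F\in\sigma^{-1}\msh_{\Lambda_1}$.
\end{lemma}

\begin{proof}
Locally, choose Poisson commuting equations for $Q_1$. The times of their flows, measured from $Q_2$, are conjugate coordinates. They commute with each other because $Q_2$ is coisotropic. After a quantised contact transformation we may thus assume that $N=N_0\times\RR^m$, and that $Q_1$ and $Q_2$ are defined by the vanishing of the momenta and the positions of $\RR^m$, respectively.

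Let $r:N\to N_0$ be the projection and $i:N_0\to N$ the zero section. By \cite[\S6.6]{KS}, the functors $r^*$ and $i_*$ identify $\msh_\Lambda$ with our two categories. The map $r^*G_0\to i_*G_0$ induces the required isomorphism, both sides being $\mhom(F_0,G_0)$ for $F=r^*F_0$ \cite[\S4.4]{KS}. By Yoneda's lemma, the isomorphism determines $G^\perp$ up to a contractible choice. The local constructions therefore glue.
\end{proof}

\subsection{Springer induction and its adjoint}
Let $\pi:W\to\Sym^n\CC^2$ be the Hilbert--Chow map and $\varpi:(\CC^2)^n\to\Sym^n\CC^2$ the quotient map. Let $\tilde N$ parametrise points of $N$ together with a complete flag preserved by $X$. Forgetting the flag is a proper map $f:\tilde N\to N$, and the ordered eigenvalues of $X$ define a submersion $\lambda:\tilde N\to\CC^n$. Taking products with $\RR$, we obtain an adjoint pair
\[
\Phi=f_*\lambda^*,\qquad\Psi=\lambda_*f^!.
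\]

Call a point of $T^*\CC^n$ and a point of $T^*N$ \emph{related} if they have the same pullback at some point of $\tilde N$. Varying $X$ inside the Borel subalgebra of the flag, and then varying the flag, gives the following criterion. The points $(x_i,y_i)_i$ and $(X,Y,v;\xi,\eta,w)$ are related exactly when
\begin{equation}\label{eq related}
\eta=0,\quad w=0,\quad[X,\xi]=0,\quad\text{and the $(x_i,y_i)$ are the joint eigenvalues of $(X,\xi)$.}
\end{equation}
For jets we also require the same value of $t$. By \cite[Propositions 5.4.4, 5.4.5]{KS}, every point of $\sss(\Phi F)$ is related to a point of $\sss(F)$.

Put $\Pi=\pi^{-1}(\Sym^nL)$. Near $\sigma(W)$, the points related to the lift of $L^n$ form the lift of $\Pi_1$. In particular $\Pi$ is isotropic \cite[Proposition 8.3.11]{KS}. By the microsupport estimate, $\Phi$ passes to the microlocal quotients over each open subset of $\Sym^n\CC^2\times\RR$. Sheafifying and using (M3), we obtain a morphism of sheaves of categories on $\Sym^nL$,
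\[
\Phi:\varpi_*\msh_{L^n}\longrightarrow\pi_*\msh'_\Pi .
\]

\begin{proposition}\label{pr adjoint}
This morphism has a right adjoint which commutes with restriction to open subsets of $\Sym^nL$.
\end{proposition}

\begin{proof}
Fix $z\in\Sym^nL$ and a germ $G$ of $\pi_*\msh'_\Pi$ at $z$. Normalise the lifts to have $t=0$ over $z$, and put
\[
P=\varpi^{-1}(z)\times\{0\},\qquad Z=\sigma(\pi^{-1}(z))\times\{0\}.
\]
Let $Z^+\subset J^1N$ be the closed set of points related to $P$. It is not compact, and this is the reason for using the second thickening. Near $Z$ it lies in $Q_1\times\RR$, so there it meets $\hat\Pi_2$ only in the compact set $Z$.

\emph{Step 1: adapted representatives.} Call a tame sheaf $K$ \emph{adapted} if $\sss(K)\cap Z^+\subset Z$, its support lies over a compact subset of $N$, and its non-zero microsupport lies in $J^1N$ over a compact subset of $T^*N$. For such $K$, the map $f\times\mathrm{id}_\RR$ is non-characteristic and $\lambda\times\mathrm{id}_\RR$ is proper on the support of $f^!K$. By \cite[Propositions 5.4.4, 5.4.13]{KS},
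\begin{equation}\label{eq Psi}
\text{every point of $\sss(\Psi K)$ is related to a point of $\sss(K)$.}
\end{equation}
Any tame $K$ with $\sss(K)\subset\hat\Pi_2$ near $Z$ maps to an adapted sheaf, invertibly along $Z$. Indeed, take $\mathsf c_hK$, where $h=1$ near $\bar Z$ and $h$ has small support. Over $\operatorname{supp}(h)$, the set $\sss(K)$ meets $Z^+$ only in $Z$. For small $s$, the set $\sss(K^{-s})$ can then meet $Z^+$ there only close to $Z$. The flow is a translation close to $Z$, so our choice of $s$ excludes this.

\emph{Step 2: the candidate.} By Lemma \ref{lm represent} and Step 1, there is an adapted $K$ representing $G^\perp$ on a neighbourhood $\Omega$ of $Z$. The points of $\sss(K)$ which satisfy the first three equations of \eqref{eq related} form a set which is proper over $\Sym^n\CC^2\times\RR$. Its fibre over $(z,0)$ lies in $Z$. Its nearby fibres therefore lie in $\Omega$, and hence in $(Q_1\times\RR)\cap\hat\Pi_2=\sigma(\hat\Pi)$.

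This has two consequences. First, $K$ is also an adapted representative of $G^\perp$ at every point of $\Sym^nL$ near $z$. Second, by \eqref{eq Psi}, $\Psi K$ defines a section of $\varpi_*\msh_{L^n}$ near $z$. The counit $\Phi\Psi K\to K$ and Lemma \ref{lm perp} give a morphism $\epsilon:\Phi\Psi K\to G$ near $z$.

\emph{Step 3: the universal property.} We claim that $\epsilon$ induces an isomorphism
\[
\varpi_*\mhom(F,\Psi K)\longrightarrow\pi_*\mhom(\Phi F,G)
\]
for every local section $F$ of $\varpi_*\msh_{L^n}$ near $z$. By Step 2 it suffices to treat the stalk at $z$. Represent $F$ by a constructible sheaf and consider
\[
\varinjlim_{F',K'}\Hom(F',\Psi K')=\varinjlim_{F',K'}\Hom(\Phi F',K').
\]
Here $F'\to F$ is invertible at $P$ with $F'$ constructible, and $K\to K'$ is invertible along $Z$ with $K'$ adapted.

On the left, take the colimit over $F'$ first. By (M3) it is $\Gamma(P,\mhom(F,\Psi K'))$. The cone of $K\to K'$ vanishes along all of $Z^+$, so by \eqref{eq Psi} this is independent of $K'$.

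On the right, take the colimit over $K'$ first. By Step 1, the adapted $K'$ are cofinal among the tame ones. Lemma \ref{lm represent} then gives $\Gamma(Z,\mhom(\Phi F',K))$, which is independent of $F'$ and equals $\Gamma(Z,\mhom(\Phi F,G))$. This proves the claim.

Pairs $(\Psi K,\epsilon)$ with this property are unique up to a contractible choice, so they glue to the required adjoint.
\end{proof}

\subsection{Proof of the correspondence}

\begin{proof}[Proof of Theorem \ref{tm McKay}]
The map $(\lambda,f)$ is a small resolution of $\CC^n\times_{\Sym^n\CC}N$, being a smooth base change of the Grothendieck--Springer resolution. The kernel of $\Phi$ is thus the intersection complex of this variety, and is canonically $\sym_n$-equivariant. As in Laumon's construction \cite{Lau}, we obtain
\[
\bar\Phi=\Phi(-)^{\sym_n}:(\varpi_*\msh_{L^n})^{\sym_n}\longrightarrow\pi_*\msh'_\Pi.
\]
Invariants and coinvariants agree, so the adjoint of Proposition \ref{pr adjoint} lifts to a right adjoint $\bar\Psi$ of $\bar\Phi$, again compatible with restriction.

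Call $z=\sum m_iz_i$ \emph{good} if the distinct points $z_i$ lie in $L^\circ$ and have distinct $x$-coordinates. If $z$ is good and reduced, then $f$ is an $\sym_n$-covering there, and $\bar\Phi$ is an equivalence on stalks. Such points are dense in $\Sym^nL$. By (M1), the unit $\mathrm{id}\to\bar\Psi\bar\Phi$ is invertible everywhere, so $\bar\Phi$ is fully faithful.

Now let $z$ be any good point, and write $L$ as the graph of $\varphi'$ near the $z_i$. An equivariant germ at $z$ is induced from $F=M\otimes E_{\varphi(x_1)+\dots+\varphi(x_n)}$, where $M$ is a complex of representations of $\prod\sym_{m_i}$. Let $\mathcal A$ be the subsheaf of equivariant objects for which this action is trivial at every good point. The invariants of the Springer sheaf form the constant sheaf. So for a trivial action, the projection formula gives
\[
\bar\Phi F=M\otimes E_{\operatorname{tr}\varphi(X)}.
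\]
This is the constant object $M$ on the graph $Y=\varphi'(X)$, which is $L^{[n]}$. The scheme $L^{[n]}$ has a single point over $z$ and is smooth there. Hence $\bar\Phi$ identifies $\mathcal A_z$ with $(\pi_*\msh'_{L^{[n]}})_z$.

Over a cycle with $k$ distinct points, the fibre of $\pi$ has dimension $n-k$ \cite{Bri}. The cycles with $k$ distinct points which are not good form a set of dimension at most $k-1$. So the part of $\Pi$ outside the good locus has dimension less than $n$. By (M1), supports and isomorphisms in $\msh'_\Pi$ are detected over the good locus. Thus $\bar\Phi$ maps $\mathcal A$ into $\pi_*\msh'_{L^{[n]}}$. Conversely, if $G$ is supported on $L^{[n]}$, then $\bar\Psi G$ lies in $\mathcal A$ and the counit $\bar\Phi\bar\Psi G\to G$ is invertible, since both statements hold over the good locus. Therefore $\mathcal A\simeq\pi_*\msh'_{L^{[n]}}$.

By Proposition \ref{pr Kunneth}, equivariant objects of $\msh(L^n)$ are modules over $A^{\otimes n}\rtimes\sym_n$, with underlying complex the microstalk at $(c,\dots,c)$. On $(L^\circ)^n$ they are equivariant local systems. Stabilisers are generated by transpositions, and the fixed locus of a transposition is connected and contains $(c,\dots,c)$. So an object lies in $\mathcal A$ exactly when $\sym_n$ acts trivially on the cohomology of that microstalk.
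\end{proof}

\section{Mirror symmetry for compactified Jacobians}\label{se main}

We return to $C\subset S$. We first transfer microsheaves from $\Jac_C$ to a Hilbert scheme of the plane, and then identify the resulting category.

\subsection{The Abel--Jacobi map as a symplectic reduction}
The normal bundle of $C$ is $\omega_C$, whose sections form a vector bundle in any family. By the $T^1$-lifting criterion, the deformations of $C$ in $S$ are unobstructed. They form a family $\mathcal C\to\mathbb B$ over a ball of dimension $g$. Let $\mathsf h:\mathcal M\to\mathbb B$ be its relative compactified Jacobian, in any fixed degree. This is an open subset of the moduli space of simple sheaves on $S$. It is smooth and symplectic by Mukai's theorem \cite{Muk}, whose proof only requires the sheaves to have compact support. The central fibre $\Jac_C$ is Lagrangian.

\begin{remark}\label{re all curves}
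Every integral projective curve with planar singularities lies on some $S$. Take neighbourhoods in $\CC^2$ of its singular germs, and a neighbourhood of the zero section in the cotangent bundle of the rest of the curve. Glue them along annuli by the symplectic maps $(x,y)\mapsto(x,y-\varphi_i'(x))$.
\end{remark}

Fix $n\geq\max(2,2g)$ and put $C^\times=C\setminus\infty$.

\begin{proposition}\label{pr AJ}
Pullback along the Abel--Jacobi map gives an equivalence $\msh(\Jac_C)\simeq\msh'((C^\times)^{[n]})$.
\end{proposition}

\begin{proof}
Let $Q$ be the relative Hilbert scheme of $n$ points on $\mathcal C\to\mathbb B$, and extend $\infty$ to a section. Define $q:Q\to\mathcal M$ by sending a subscheme $\zeta$ to $\mathcal I_\zeta^\vee$, twisted by a suitable multiple of this section. This map is a $\mathbb P^{n-g}$-bundle, and the subschemes containing the section form a hyperplane subbundle \cite[\S8]{AK}. The map $Q\to S^{[n]}$ is an immersion, because $H^0(C,\mathcal I_\zeta\otimes\omega_C)=0$. After shrinking $\mathbb B$, it is an embedding.

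Mukai's construction attaches a closed two-form to any family of compactly supported sheaves, by integrating $\mathrm{ch}_2\wedge\omega_S$. This form is additive in exact sequences \cite[Chapter 10]{HL}. For general $\zeta$, the sheaf $q(\zeta)$ is built from the structure sheaf of the curve, skyscrapers at the section, and skyscrapers at the points of $\zeta$. Hence
\[
\omega_{S^{[n]}}|_Q=q^*(\omega_{\mathcal M}+\mathsf h^*d\alpha)
\]
for a one-form $\alpha$ on $\mathbb B$. The vector field dual to $\mathsf h^*\alpha$ is vertical, and its flow takes $\omega_{\mathcal M}$ to $\omega_{\mathcal M}+\mathsf h^*d\alpha$ while preserving $\Jac_C$. We may therefore assume that $\alpha=0$. The codimension of $Q$ is $n-g$, which is the dimension of the fibres of $q$. So $Q$ is coisotropic, with reduction $\mathcal M$, and $q^{-1}(\Jac_C)=C^{[n]}$.

The bundle $T_q$ is dual to the normal bundle of $Q$. Moreover, $Q$ is cut out transversally in $S^{[n]}\times\mathbb B$ by a section of the tautological bundle of $\mathcal O(\mathcal C)$. On $C^{[n]}$ we get
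\[
-c_1(T_q)=c_1(\omega_C^{[n]})=c_1(\mathcal T)+c_1(\mathsf{Nm}\,\omega_C).
\]
The last class is even, because $\omega_C$ has even degree. Thus the twist in (M4) cancels the twist defining $\msh'$. The complement of the hyperplane subbundle is an affine bundle over $\mathcal M$. It has a $C^\infty$ section and contractible fibres, so (M4) gives the result.
\end{proof}

\begin{lemma}\label{lm chart}
There is an open subset $L\subset C^\times$, whose complement in $C$ is a closed disc in the smooth locus, and a symplectic embedding into $\CC^2$ of a neighbourhood of $L$ in $S$, with $x$ not constant on $L$. Restriction gives equivalences $\msh(C^\times)\simeq\msh(L)$ and $\msh'((C^\times)^{[n]})\simeq\msh'(L^{[n]})$.
\end{lemma}

\begin{proof}
The curve $C^\times$ has a Stein neighbourhood in $S$ \cite{Siu}. On it, choose a holomorphic function $x$ which is not constant on $C^\times$ and has $dx\neq0$ at the singular points of $C$. Choose a finite graph $\mathsf G\subset C^\times$ which contains the singular points, avoids the other critical points of $x|_{C^\times}$, and has an open disc as its complement in $C$. In general position, $x|_{\mathsf G}$ is locally injective with finitely many double points. It then factors through an embedding of $\mathsf G$ in an open Riemann surface $\mathsf X$ which is \'etale over $\CC$.

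Along $\mathsf G$, the local solutions $y$ of $dy\wedge dx=\omega_S$ form a torsor under $\mathcal O_{\mathsf X}|_{\mathsf G}$. Open Riemann surfaces are Stein, so there is a global solution. After adding a function on $\mathsf X$, we may assume that $y$ separates the double points. The local symplectomorphism $(x,y)$ is now injective on $\mathsf G$, and hence near $\mathsf G$. Take for $L$ the complement of a large closed disc in $C\setminus\mathsf G$.

Choose an isotopy which shrinks $C^\times$ into $L$, preserves $L$, and is the identity near $\mathsf G$. Near a given cycle, the pair $(S^{[n]},C^{[n]})$ is the product of a factor for the singular points and a factor for the smooth points. In the second factor the Lagrangian is smooth. By (M4), the direct image of $\msh'_{C^{[n]}}$ on $\Sym^nC$ is locally constant along the tracks of the induced homotopy. Its sections over $\Sym^nC^\times$ and $\Sym^nL$ therefore agree. The same argument applies to $\msh_C$.
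\end{proof}

\subsection{The mirror equivalence}

\begin{theorem}\label{tm main}
The scheme $\Loc_C$ is smooth of pure dimension $2g$, and $\msh(\Jac_C)\simeq\QCoh(\Loc_C)$. The microstalk at the smooth point $q(nc)$ corresponds to global sections.
\end{theorem}

\begin{proof}
By Proposition \ref{pr AJ}, Lemma \ref{lm chart} and Theorem \ref{tm McKay}, $\msh(\Jac_C)$ is the category of modules over $A^{\otimes n}\rtimes\sym_n$ on whose cohomology $\sym_n$ acts trivially. This subcategory is closed under limits, colimits and truncations. As in Proposition \ref{pr curve}, the forgetful functor identifies it with $\Mod(B)$ for a dg algebra $B$ in degrees $\leq0$. By (M1), $B$ is of finite type, and hence is a perfect bimodule over itself \cite{TV}.

An object of the heart is a vector space with $n$ commuting actions of $H^0(A)$. These actions coincide, because $\sym_n$ acts trivially. Since $n\geq2$, such an object is just an $R$-module. Thus $H^0(B)=R$, and we must show that $R$ is smooth and that $B\to R$ is an equivalence.

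Let $\CC_{\mathcal E}$ and $\CC_{\mathcal E'}$ be the residue fields at two closed points $\mathcal E,\mathcal E'$ of $\Loc_C$. As $B$-modules, they correspond to $\mathcal E^{\otimes n}$ and $\mathcal E'^{\otimes n}$. Finite-dimensional $A$-modules are perfect, since $A$ is of finite type. Therefore
\[
\Ext^*_B(\CC_{\mathcal E},\CC_{\mathcal E'})=\big(\Ext^*_A(\mathcal E,\mathcal E')^{\otimes n}\big)^{\sym_n}.
\]
We evaluate this using Proposition \ref{pr curve} and the inequality $n\geq2g$. If $\mathcal E\not\cong\mathcal E'$, then $\Ext_A^*=\CC^{2g-1}[-1]$, and the right-hand side is $\bigwedge^n\CC^{2g-1}=0$. If $\mathcal E=\mathcal E'$, then $\Ext^*_A=\CC\oplus\CC^{2g}[-1]$, and the right-hand side is the exterior algebra on $2g$ generators of degree one.

Since $H^0(B)=R$, the map
\begin{equation}\label{eq Ext}
\Ext^i_R(\CC_{\mathcal E},\CC_{\mathcal E'})\longrightarrow\Ext^i_B(\CC_{\mathcal E},\CC_{\mathcal E'})
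\end{equation}
is bijective for $i\leq1$ and injective for $i=2$. So $R$ has embedding dimension $2g$ at $\mathcal E$, and $\Ext^2_R(\CC_{\mathcal E},\CC_{\mathcal E})$ has dimension at most $\binom{2g}2$. This dimension equals $\binom{2g}2$ plus the number of relations in a minimal presentation of the completed local ring. There are thus no relations, and $R$ is smooth of dimension $2g$.

It follows that \eqref{eq Ext} is bijective for all $i$. Indeed, for distinct points both sides vanish. For equal points it is a map of exterior algebras which is bijective in degree one.

Now $R\otimes_BR\to R$ is a map of perfect complexes on $\Loc_C\times\Loc_C$. Its fibres at closed points are dual to \eqref{eq Ext}, so it is an isomorphism. If $i>0$ were minimal with $H^{-i}(B)\neq0$, we would have $H^{-i-1}(R\otimes_BR)=H^{-i}(B)\neq0$. Hence $B\simeq R$.
\end{proof}

\subsection{The mirror as a variety of flags}
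We now make $\Loc_C$ explicit, following the description of Stokes data by flags in \cite{STWZ}. Let $p$ be a singular point, with sheets $\varphi_1,\dots,\varphi_{e_p}$ in the chart of Lemma \ref{lm chart}. Along a small circle, the argument of each $\varphi_i-\varphi_j$ increases. The $\varphi_i$ therefore trace a positive braid $b_p$, whose crossings occur where the order of the $\re\varphi_i$ changes. Let $\Fl(b_p)$ be the variety of cyclic sequences of complete flags in $\CC^{e_p}$, one for each arc between crossings, with relative positions given by these changes of order.

\begin{proposition}\label{pr flags}
The variety $\Loc_C$ is non-empty and irreducible. If $C$ is rational with a single singular point $p$, which is unibranch, then $\Loc_C=\Fl(b_p)/\PGL_{e_p}$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lm split} and \ref{lm extend}, a rank one object of $\msh_{L,p}$ amounts to a vector space $V$ of dimension $e_p$ and a filtration of the constant sheaf $V$ on the circle. This filtration must split locally into lines, ordered by the $\re\varphi_i$. The same holds in families, since an extension of line bundles splits locally on the parameter space. So these objects form the stack $[\Fl(b_p)/\GL_{e_p}]$.

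The series $\varphi_i/x$ also trace a positive braid $b'$, because their differences have positive order. Hence $b_p=\Delta^2b'$, where $\Delta$ is the half twist. The variety of sequences of flags depends only on the positive braid \cite{Del}. So $\Fl(b_p)$ parametrises an open sequence of flags of type $b'$, together with one flag opposite to both of its ends. It is therefore non-empty and irreducible.

A rank one microsheaf on $L$ consists of rank one germs at the vertices of $\mathsf G$ and an isomorphism of lines along each edge. Their stack is thus a torus torsor over a product of non-empty irreducible stacks, and $\Loc_C$ is obtained from it by removing the scalar automorphisms. In the rational unibranch case we may take $\mathsf G=\{p\}$, with any Darboux chart in which $x$ is not constant on the branch.
\end{proof}

\begin{example}
For a cuspidal cubic, $\varphi=\pm\frac25x^{5/2}$ and $b_p$ has five crossings. The mirror is the surface of five cyclically ordered points of $\mathbb P^1$, with neighbours distinct, modulo $\PGL_2$. This is the Painlev\'e I character variety, in agreement with \cite{BHOS}. For the Jacobi factor of $y^3=x^4$, the braid has three strands and fourteen crossings. The mirror has dimension $14-8=6=2g$.
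\end{example}

\end{document}
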